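# Shafarevich finiteness for Calabi–Yau threefolds with mild degenerations and for symmetric hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a family of polarized Calabi–Yau threefolds of Euler characteristic greater than $-24$. We bound the height of an $S$-integral point of the base by its proximity, at the places of $S$, to a locus of non-terminal degenerations. Away from that locus there are therefore only finitely many integral points. We also prove the Shafarevich conjecture for smooth hypersurfaces in $\mathbb P^{N-1}$ invariant under the Heisenberg group, for every prime power $N$ and in every degree. The proofs compute no monodromy group. Instead we use periods of vanishing cycles to show that, in an arbitrary subfamily, the monodromy group drops along the boundary.

## 1. Introduction

Let $K\subseteq\mathbb C$ be a number field and $S$ a finite set of places of $K$ containing the archimedean ones. A *Calabi–Yau threefold* is a smooth projective connected threefold $Y$ with trivial canonical bundle and $h^1(\mathcal O_Y)=h^2(\mathcal O_Y)=0$.

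Fix a smooth projective polarized family $\mathcal Y\to\mathcal M$ over a quasi-projective $\mathcal O_{K,S}$-scheme. Put $M=\mathcal M_K$, and choose a projective compactification $\overline M$. Assume that the geometric fibers over $M$ are Calabi–Yau threefolds, and that each polarized isomorphism class occurs only finitely often.

An *arc* is a morphism $T\setminus\{0\}\to M_{\mathbb C}$, where $(T,0)$ is a smooth pointed curve. If the monodromy on $H^3$ around $0$ is finite, the threefolds have a well-defined limit with canonical singularities (Lemma 4.1). We call the arc *wild* if its monodromy is finite, its limit is singular, and no singular point of the limit is an isolated complete intersection singularity.

Let $B\subseteq\overline M\setminus M$ be the smallest closed subset defined over $K$ that contains the endpoints of all wild arcs. Write $\lambda_{B,v}$ for a local Weil function of $B$, and $h$ for an ample height on $\overline M$.

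**Theorem 1.1.** *Suppose the fibers have Euler characteristic $\chi>-24$. There is a constant $C$ such that*
$$h(x)\le C\sum_{v\in S}\lambda_{B,v}(x)+C\qquad\text{for all }x\in\mathcal M(\mathcal O_{K,S}).$$
*In particular, given a $v$-adic neighborhood of $B(K_v)$ for each $v\in S$, only finitely many $S$-integral points avoid all of these neighborhoods.*

The hypothesis says that $h^{2,1}\le h^{1,1}+11$. It holds whenever $h^{2,1}\le 12$, and for at least one member of every mirror pair.

Gorenstein terminal threefold singularities are isolated hypersurface singularities [Re], so the limit of a wild arc is never terminal. Thus $\mathcal M(\mathcal O_{K,S})$ is finite if every degeneration in the family has either infinite monodromy or a terminal limit.

For hypersurfaces we can also treat non-isolated singularities, and we obtain a finiteness theorem with no exceptional locus. Let $\Delta$ be the discriminant of forms of degree $d$ in $N$ variables. A form has *good reduction* at a prime if, once it is scaled to be primitive there, its discriminant is a unit. Write $\operatorname{lct}(f)$ for the log canonical threshold of the divisor $\{f=0\}\subseteq\mathbb P^{N-1}$.

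**Theorem 1.2.** *Let $d\ge N\ge3$. Let $\Lambda$ be a closed $K$-subvariety of the projective space of forms of degree $d$ in $N$ variables, and suppose $\operatorname{lct}(f)\ge N/d$ for every $f\in\Lambda(\mathbb C)$. Then only finitely many $f\in\Lambda(K)$ have good reduction outside $S$.*

Let $\zeta$ be a primitive $N$-th root of unity. The *Heisenberg group* $H_N\subseteq GL_N$ is generated by $x_i\mapsto x_{i+1}$ and $x_i\mapsto\zeta^ix_i$, with indices modulo $N$.

**Theorem 1.3.** *Let $N\ge3$ be a prime power and let $d\ge1$. There are only finitely many smooth $H_N$-invariant hypersurfaces of degree $d$ in $\mathbb P^{N-1}_K$ with good reduction outside $S$.*

Such hypersurfaces exist exactly when $N\mid d$. For large $d$ they depend on about $N^{-2}\binom{d+N-1}{N-1}$ parameters.

These results fall short of the full Shafarevich conjecture, both for Calabi–Yau threefolds and for hypersurfaces. We have not been able to remove $B$ from Theorem 1.1, or the threshold condition from Theorem 1.2. Remark 6.2 identifies what is missing for Theorem 1.1.

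The Shafarevich conjecture was proved for curves and abelian varieties by Faltings [Fa1]. It was then deduced for classes such as K3 surfaces [An] and complete intersections of Hodge level at most one [JL]. Lawrence and Venkatesh [LV] proved that integral points over $\mathbb Z[1/S]$ are not Zariski dense in the moduli of hypersurfaces of large degree and dimension.

Going from non-density to finiteness requires control of every subfamily. Lawrence and Sawin [LS] obtained this control for hypersurfaces in abelian varieties, and Krämer and Maculan [KM] for many other irregular varieties. Both use the rank-one local systems on the fibers. For simply connected fibers these are not available, and the general result is a subpolynomial bound on the number of points of bounded height [ELV].

Proofs of the Bombieri–Lang conjecture have very recently been announced by Alpöge and a collaborator and by OpenAI, and the first announcement includes Vojta's conjecture (see the reports in [A1], [A2]). Vojta's conjecture would give finiteness in all the situations above. We have not seen these proofs and do not use them.

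### 1.1. Outline of the proof

Let $X$ be a component of the Zariski closure of the integral points, and let $E$ be a boundary divisor of $X$. We know nothing about the monodromy group of $X$. What we can do is compare it with the monodromy group of a punctured neighborhood of $E$. We call $E$ *small* if the second group has smaller dimension.

A small divisor splits into many disjoint components in the tower of level covers. The subspace theorem then shows that it contributes only $o(h)$ to the height of an integral point. This use of the subspace theorem is due to Corvaja and Zannier [CZ] and Levin [Le]. Splitting a divisor in a cover appears in Faltings [Fa2], and large fundamental groups are exploited in [ELV], [AM] and [GP].

Next, suppose $E$ is not small. By the semisimplicity of monodromy, the holomorphic volume form on every nearby smooth fiber must then have all its vanishing periods equal to zero. We rule this out in two situations.

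- At an isolated complete intersection singularity we use the freeness of the Brieskorn lattice. Sun, Yu and Zuo [SYZ] used a closely related non-vanishing statement, for isolated hypersurface singularities, to prove rigidity of Calabi–Yau families.
- For a projective hypersurface we pair the volume form with the Hessian.

Finally, the boundary must account for a positive proportion of the height. For hypersurfaces this holds because the discriminant is ample. For Calabi–Yau threefolds it follows from the relation of Bershadsky, Cecotti, Ooguri and Vafa [BCOV] among Hodge bundles. The threshold $-24$ was found by Fang and Lu [FL] in their study of complete families.

### 1.2. Outline of the paper

Section 2 contains the Diophantine argument, and Section 3 the criterion for smallness. Sections 4 and 5 verify the criterion for threefolds and for hypersurfaces. The theorems are proved in Section 6.

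## 2. Integral points near a divisor with small monodromy

In Sections 2 through 5 we use the following notation.

- $\mathcal Y\to\mathcal M$ is a smooth projective family of relative dimension $m$ over an $\mathcal O_{K,S}$-scheme of finite type.
- $\overline X$ is a smooth projective geometrically irreducible $K$-variety of dimension $e\ge1$.
- $D\subseteq\overline X$ is a simple normal crossings divisor with geometrically irreducible components, and $X=\overline X\setminus D$.
- $Y\to X$ is the pullback of $\mathcal Y$ along a morphism $X\to\mathcal M_K$.
- $V$ is the local system on $X(\mathbb C)$ with fibers $H^m(Y_x,\mathbb Z)/\text{torsion}$. Its monodromy group is $\Gamma$, with Zariski closure $G$.

For a component $E$ of $D$, let $E^\circ$ be the complement in $E$ of the other components. Let $\Gamma_E\subseteq\Gamma$ be the image of the fundamental group of a punctured tubular neighborhood of $E^\circ$. It does not change if $E^\circ$ is replaced by a dense Zariski open subset.

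**Definition 2.1.** The component $E$ is *small* if the Zariski closure of $\Gamma_E$ has dimension less than $\dim G$.

We write $m_S(x,E)=\sum_{v\in S}\lambda_{E,v}(x)$. Heights and Weil functions are normalized so that heights and such sums are unchanged by extension of $K$.

**Proposition 2.2.** *Suppose $E$ is small. Let $A$ be ample on $\overline X$, and let $\epsilon>0$. Then*
$$m_S(x,E)\le\epsilon h_A(x)+O(1)$$
*for all $x\in X(K)$ that map into $\mathcal M(\mathcal O_{K,S})$ and lie outside a proper closed subset.*

*Proof.* We may assume that $A$ and $A+E$ are very ample.

Fix a prime $\ell$. Let $\Gamma_n$ and $\Gamma_{E,n}$ be the images of $\Gamma$ and $\Gamma_E$ modulo $\ell^n$, and put $r_n=[\Gamma_n:\Gamma_{E,n}]$. These indices are unbounded. Otherwise the $\ell$-adic closure of $\Gamma_E$ would have finite index in that of $\Gamma$, and the Zariski closures would have the same dimension.

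Let $X'\to X$ be a geometric component of the finite étale cover that parametrizes bases of $V/\ell^nV$. It is Galois with group $\Gamma_n$. The fiber over a point $x$ as in the statement splits over an extension of bounded degree, unramified outside $S$ and $\ell$. By the Hermite–Minkowski theorem there is a single number field $K'$ such that every such $x$ lifts to some $x'\in X'(K')$.

Let $\pi:\overline X'\to\overline X$ be the normalization of $\overline X$ in $X'$. Locally, $\overline X'$ is the quotient of a Kummer cover of a polydisk by a finite group. So $\mathcal F=\pi_*\mathcal O$ is locally free of rank $|\Gamma_n|$, and $\pi^{-1}(E)$ is locally irreducible. Hence
$$\pi^*E=F_1+\dots+F_{r_n},$$
where the $F_j$ are effective Cartier divisors with disjoint supports, permuted transitively by $\Gamma_n$. Enlarge $K'$ so that they are all defined over it.

Fix an integer $a>4/\epsilon$. As $k\to\infty$,
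$$q:=h^0(\overline X',k\pi^*A)\sim|\Gamma_n|\,(A^e)\,k^e/e!.$$
The sections that vanish on $akF_j$ have codimension at most
$$h^0(akF_j,k\pi^*A)=\frac1{r_n}h^0\big(akE,\mathcal F(kA)\big)\le\frac1{r_n}\sum_{i=0}^{ak-1}h^0\big(E,\mathcal F(kA-iE)\big).$$
Since $A$ and $A+E$ are very ample, each summand is at most $h^0(E,\mathcal F((a+1)kA))$. The codimension is therefore at most
$$\frac{|\Gamma_n|}{r_n}\cdot\frac{a(a+1)^{e-1}(A^{e-1}\cdot E)}{(e-1)!}\,k^e\,(1+o(1)).$$
Choose $n$, and then $k$, so large that this is at most $q/2$ and $k\pi^*A$ is very ample. For each $j$ choose a basis $\mathcal B_j$ of $H^0(\overline X',k\pi^*A)$, at least half of whose elements vanish on $akF_j$.

Let $S'$ be the set of places of $K'$ above $S$. Schmidt's subspace theorem [BG, Chapter 7] gives, outside a proper closed subset,
$$\sum_{w\in S'}\max_j\sum_{s\in\mathcal B_j}\lambda_{\operatorname{div}(s),w}(x')\le(q+1)\,k\,h_A(x)+O(1).$$
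Because the $F_j$ are disjoint, $\lambda_{\pi^*E,w}\le\max_j\lambda_{F_j,w}+O(1)$. So the left side is at least $\frac q2\,ak\,m_S(x,E)-O(1)$. Thus $m_S(x,E)\le(4/a)h_A(x)+O(1)$. ∎

## 3. Boundary monodromy and the volume form

In this section and the next two we work over $\mathbb C$. We assume that the fibers have $h^{m,0}=1$ and that $\Gamma$ is trivial modulo $3$. Then $\Gamma$ is neat, so $G$ is connected and the local monodromy around each component of $D$ is unipotent. By Deligne [De1, 4.2.9], $G$ is semisimple.

**Lemma 3.1.** *If the local monodromy around $E$ is nontrivial, then $E$ is small.*

*Proof.* The local monodromy is central in $\Gamma_E$, and $G$ has no nontrivial central unipotent element. ∎

**Definition 3.2.** A *model along $E$* consists of:

- a smooth variety $X_1$ of dimension $e$, with a smooth connected divisor $E_1$;
- a quasi-finite map $g:X_1\to\overline X$ with $g^{-1}(D)=E_1$ as sets and $g(E_1)\subseteq E^\circ$;
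- a flat projective family $Y_1\to X_1$ extending the pullback of $Y$.

After shrinking $X_1$, the groups $H^m(Y_{1,b},\mathbb Q)$ form a local system as $b$ varies over $E_1$. For $z\notin E_1$ near $b$, put
$$U_z=\operatorname{im}\big(H^m(Y_{1,b},\mathbb Q)\to H^m(Y_{1,z},\mathbb Q)\big),$$
the image of specialization. These spaces form a local subsystem $U$ of $V_{\mathbb Q}$ on a punctured tubular neighborhood of $E_1$. A class lies in $U_{\mathbb C}$ exactly when its periods on all vanishing cycles are zero.

**Proposition 3.3.** *Suppose $E$ is not small. Take a model along $E$ whose fibers over $E_1$ have Du Bois singularities. Then $H^{m,0}(Y_{1,z})\subseteq U_z\otimes\mathbb C$ for every $z\notin E_1$ near $E_1$.*

*Proof.* By [De2, 1.13] we can write $V_{\mathbb C}=\bigoplus_iV_i\otimes W_i$ as complex variations of Hodge structure, where the $V_i$ are irreducible local systems and the $W_i$ are constant.

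The top Hodge bundle $F^m$ has rank one. It is therefore the tensor product of the top Hodge bundle of a single $V_i$ with a line in $W_i$. Tensoring $V_i$ with that line gives an irreducible local subsystem $V'\subseteq V_{\mathbb C}$ that contains $F^m$ at every point.

By Lemma 3.1 the local monodromy around $E$ is trivial. So the variation of Hodge structure extends across $E^\circ$, and its fiber at $g(b)$ is the limit Hodge structure $H_{\lim}$ of any transversal disk at $b$ [Sc]. By continuity, $F^mH_{\lim}\subseteq V'$.

The specialization map $H^m(Y_{1,b})\to H_{\lim}$ is a morphism of mixed Hodge structures. Since $Y_{1,b}$ is Du Bois, this map is an isomorphism on $\operatorname{Gr}_F^0$ (Steenbrink; see [KLSV, §1]). Thus $U$ is a rational sub-Hodge structure of $H_{\lim}$ that contains $H^{0,m}$. It therefore also contains $H^{m,0}=F^mH_{\lim}$. In particular $V'\cap U_{\mathbb C}\ne0$.

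The subspace $U$ is stable under a finite-index subgroup of $\Gamma_E$. Since $E$ is not small and $G$ is connected, $U$ is stable under $G$. As $V'$ is irreducible, $V'\subseteq U_{\mathbb C}$. ∎

## 4. Degenerations of Calabi–Yau threefolds

In this section the fibers of $Y\to X$ are Calabi–Yau threefolds, with polarization $L$.

### 4.1. Limits

The following is a standard consequence of the minimal model program.

**Lemma 4.1.** *Suppose an arc has finite monodromy. After a finite base change, the family extends over $0$ to a flat projective family with the following properties: the relative dualizing sheaf is trivial near the special fiber, a power of $L$ extends to a relatively ample line bundle, and the special fiber has canonical singularities. This special fiber is unique.*

*Proof.* Take a semistable model with trivial monodromy. The limit Hodge structure is pure. By the local invariant cycle theorem, some component of the special fiber has $h^{3,0}\ne0$, so it is not uniruled.

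By [Fu] and [KLSV, §1], the minimal model program then gives a $\mathbb Q$-factorial model with trivial canonical class. It has the same general fiber, and its special fiber is irreducible with canonical singularities.

Pass to the relative ample model of the closure of $L$, which exists by [BCHM]. This modification is small and crepant. By adjunction the new special fiber is klt with trivial canonical class, hence canonical.

In any such model, the special fiber is the unique divisor along which the relative volume form has minimal log discrepancy. So two such models agree in codimension one, and they are the Proj of the same ring. ∎

Suppose the local monodromy around $E$ is trivial. Choose a rational map $\overline X\dashrightarrow\mathbb P^{e-1}$ that is generically finite on $E$. Its geometric generic fiber is a curve over a field isomorphic to $\mathbb C$. Apply Lemma 4.1 to this curve and spread out.

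This gives a model along $E$ with trivial relative dualizing sheaf. Its fibers over $E_1$ are canonical, and they are the limits of the arcs through the corresponding points. We call $E$ *removable* if its local monodromy is trivial and the general one of these fibers is smooth.

### 4.2. A nonzero period

**Lemma 4.2.** *Let $\mathcal Z\to T$ be a flat family over a disk, smooth over $T\setminus\{0\}$. Let $p$ be an isolated complete intersection singular point of $Z_0$, of dimension $m\geq 1$. Let $\omega$ generate the relative dualizing sheaf at $p$. For small $t\ne0$, the class of $\omega_t$ in the cohomology of the Milnor fiber at $p$ is nonzero.*

*Proof.* Near $p$, the family is cut out in $\mathbb C^{m+c}\times T$ by equations $g_1(z,t),\dots,g_c(z,t)$. Put $k=c+1$ and
$$\Phi=(g_1,\dots,g_c,t):(\mathbb C^{m+k},0)\to(\mathbb C^k,0),\qquad d\Phi=d\Phi_1\wedge\dots\wedge d\Phi_k.$$
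Then $\omega_t$ is the restriction of $\alpha/d\Phi$ to $\Phi^{-1}(0,t)$, for some nowhere vanishing form $\alpha$ of top degree.

We use Greuel's theorem ([Gr]; see also [Lo, Chapter 8]). It says that the Brieskorn lattice
$$\mathcal H=\Omega^{m+k}\big/\big(d\Phi\wedge d\Omega^{m-1}\big)$$
is a free module of finite rank over $\mathcal O_{\mathbb C^k,0}$. Moreover, away from the discriminant, $\alpha\mapsto[\alpha/d\Phi]$ identifies the associated vector bundle with the bundle of middle cohomology groups of the Milnor fibers.

Since $p$ is singular, $d\Phi$ vanishes at $0$. So evaluation at $0$ is well defined on the fiber of $\mathcal H$ at the origin of $\mathbb C^k$, and it does not kill $\alpha$. Thus the section $[\alpha]$ is nonzero at the origin, and therefore at all nearby points. ∎

**Proposition 4.3.** *Suppose the map $X\to M$ extends to $\overline X\to\overline M$. Then every component $E$ of $D$ is small, is removable, or maps into $B$.*

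*Proof.* Suppose $E$ has none of these properties. By Lemma 3.1 its local monodromy is trivial, so we have the model constructed above.

For general $b\in E_1$, the fiber $Y_{1,b}$ is singular, and arcs through $b$ are not wild. So this fiber has an isolated complete intersection singular point $p$.

Canonical singularities are Du Bois. By Proposition 3.3, the class of the volume form on a nearby fiber comes from $H^3(Y_{1,b},\mathbb C)$. Such a class restricts to zero on the Milnor fiber at $p$, because the restriction factors through the cohomology of a contractible neighborhood of $p$ in $Y_1$. This contradicts Lemma 4.2. ∎

### 4.3. The size of the boundary

**Proposition 4.4.** *Suppose $\chi>-24$ and the Kodaira–Spencer map of $Y\to X$ is generically injective. Then the sum of the components of $D$ that are not removable is a big divisor.*

*Proof.* Let $f$ be any smooth projective family of Calabi–Yau threefolds over a smooth base. Let $c_i$ be the Chern classes of its relative tangent bundle, and put $\lambda=c_1(F^3)$. A computation with Chern roots gives
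$$\sum_p(-1)^pp\,\operatorname{ch}(\Omega_f^p)\operatorname{td}(T_f)=-c_2+\tfrac32c_3-\tfrac1{12}c_1c_3+\cdots.$$
We have $c_1=-f^*\lambda$ and $f_*c_3=\chi$. So Grothendieck–Riemann–Roch gives, in the rational Picard group of the base,
$$\sum_{p,q}(-1)^{p+q}p\,c_1(R^qf_*\Omega_f^p)=\frac{\chi}{12}\lambda.$$
The bundles with $p=q$ are flat with finite monodromy, and the only other nonzero ones have $p+q=3$. By Serre duality the left side is $-3\lambda-c_1(F^2/F^3)$. Hence
$$\Big(2+\frac\chi{12}\Big)\lambda+c_1(F^2)=0.\tag{1}$$

Let $\overline F^p$ be the Deligne extensions of the Hodge bundles to $\overline X$, and put
$$\Xi=\Big(2+\frac\chi{12}\Big)c_1(\overline F^3)+c_1(\overline F^2).$$
By Griffiths's curvature formula, the Hodge metrics on $\det F^3$ and $\det F^2$ are semipositive. The first is strictly positive wherever the Kodaira–Spencer map is injective. Since the local monodromies are unipotent, $\det\overline F^2$ is nef and $\overline F^3$ is nef and big [Ko1, §5]. As $\chi>-24$, the class $\Xi$ is big.

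Let $X^+$ be the union of $X$ with the sets $E^\circ$ for removable $E$. After a finite cover, and away from a subset of codimension two, $Y$ extends to a smooth projective family over $X^+$. The Hodge bundles of that family are the pullbacks of the $\overline F^p$.

By (1) and pushforward, $\Xi$ vanishes in $\operatorname{Pic}(X^+)_{\mathbb Q}$. So $\Xi$ is a rational linear combination of the components that are not removable. Their sum is therefore big. ∎

## 5. Degenerations of hypersurfaces

Let $n\ge2$. In this section $F$ denotes a form of degree $n+1$ in $x_0,\dots,x_n$. We write $\operatorname{Hess}F$ for its Hessian determinant, and put
$$\Omega=\sum_i(-1)^ix_i\,dx_0\cdots\widehat{dx_i}\cdots dx_n.$$

**Lemma 5.1.** *If $\{F=0\}\subseteq\mathbb P^n$ is singular, then $\operatorname{Hess}F$ lies in the Jacobian ideal $J=(\partial_0F,\dots,\partial_nF)$.*

*Proof.* Choose $s>\deg\operatorname{Hess}F$. Let $R=\mathbb C[x]/(J+(x)^{s+1})$, with maximal ideal $\mathfrak m$. Since the hypersurface is singular, $R_s\ne0$.

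By Euler's identity, the rows of the Hessian matrix are relations among the generators $x_i$ of $\mathfrak m$. So $\operatorname{Hess}F$ lies in the Fitting ideal $\operatorname{Fitt}_0(\mathfrak m)$.

Wiebe's theorem [BH, Theorem 2.3.16] says that if this ideal is nonzero, then $R$ is a complete intersection and $\operatorname{Fitt}_0(\mathfrak m)$ is its one-dimensional socle. In that case it equals $R_s$. Either way $\operatorname{Hess}F$, which has smaller degree, vanishes in $R$. Hence it lies in $J$. ∎

**Proposition 5.2.** *Suppose there is a model along $E$ given by a family of hypersurfaces $Y_z=\{F_z=0\}\subseteq\mathbb P^n$. Suppose that for $b\in E_1$ the hypersurface $Y_b$ is singular and the pair $(\mathbb P^n,Y_b)$ is log canonical. Then $E$ is small.*

*Proof.* Suppose not. Put $\omega_z=\operatorname{Res}(\Omega/F_z)$. The fibers $Y_b$ are Du Bois [KK]. By Proposition 3.3, $\omega_z\in U_{\mathbb C}$ for all $z\neq b$ in a small transversal disk at $b$. We trivialize $V$ on this punctured disk.

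For any hypersurface $Y\subseteq\mathbb P^n$ there is a tube map
$$\tau:H^{n-1}(Y)\to H^n(\mathbb P^n,Y)\cong H_n(\mathbb P^n\setminus Y),$$
compatible with specialization. When $Y$ is smooth, $\int_{\tau(u)}\eta$ is a fixed nonzero multiple of $\int_Yu\cup\operatorname{Res}\eta$.

Choose a basis $u_i$ of $U$. The classes $\tau(u_i)$ are represented by compact cycles $\gamma_i$ in $\mathbb P^n\setminus Y_b$. These cycles also avoid $Y_z$ for $z$ near $b$.

Write $\omega_z=\sum_ia_i(z)u_i$. The subspace $U$ is a sub-Hodge structure of the limit Hodge structure and contains the classes coming from $\mathbb P^n$. So the cup product is nondegenerate on $U$. The integrals $\int_{\gamma_i}\Omega/F_z$ converge as $z\to b$, and hence so do the $a_i(z)$. Put
$$\gamma(z)=\sum_ia_i(z)\gamma_i,\qquad\gamma=\lim_{z\to b}\gamma(z).$$

For $z\ne b$ we claim that
$$\int_{\gamma(z)}\frac{P\,\Omega}{F_z^{\,n-1}}=0,\qquad\int_{\gamma(z)}\frac{\operatorname{Hess}(F_z)\,\Omega}{F_z^{\,n}}=c.\tag{2}$$
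Here $P$ is any form of degree $(n-2)(n+1)$, and $c\ne0$ is independent of $z$.

The residue of the first integrand lies in the step $F^1$ of the Hodge filtration, which is orthogonal to $\omega_z$. This gives the first equality.

For the second, the formula of Carlson and Griffiths [CG] expresses the cup product as a nonzero constant, depending only on $n$, times the Grothendieck residue of $\operatorname{Hess}F_z$ with respect to $\partial_0F_z,\dots,\partial_nF_z$. That residue is the Milnor number $n^{n+1}$.

Letting $z\to b$, we see that (2) also holds for $\gamma$ and $F_b$. By Lemma 5.1 we can write $\operatorname{Hess}F_b=\sum_iA_i\,\partial_iF_b$. On $\mathbb P^n\setminus Y_b$ we then have, modulo exact forms,
$$\frac{\operatorname{Hess}(F_b)\,\Omega}{F_b^{\,n}}\equiv\frac1{n-1}\cdot\frac{\big(\sum_i\partial_iA_i\big)\Omega}{F_b^{\,n-1}}.$$
Integrating over $\gamma$ gives $c=0$, a contradiction. ∎

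The next lemma is an instance of the weak exceptionality studied by Cheltsov and Shramov [CS]. We include the proof.

**Lemma 5.3.** *Let $N$ be a power of a prime $\ell$. If $f$ is a nonzero form of degree $d$ whose divisor is $H_N$-invariant, then $N\mid d$ and $\operatorname{lct}(f)\ge N/d$.*

*Proof.* The commutator of the two generators of $H_N$ acts on forms of degree $k$ by $\zeta^{\pm k}$. Taking determinants, an invariant space of such forms of dimension $r$ satisfies $N\mid kr$. Applied to the line spanned by $f$, this gives $N\mid d$.

Suppose $\operatorname{lct}(f)<N/d$. Choose a rational $c<N/d$ such that the multiplier ideal $\mathcal J$ of $c\cdot\operatorname{div}(f)$ is nontrivial. Let $P$ be the Hilbert polynomial of the subscheme it defines. Then $\deg P\le N-2$.

By Nadel vanishing,
$$P(k)=h^0(\mathcal O(k))-h^0(\mathcal J(k))\qquad\text{for }k\ge0.$$
So $P(0)=1$. By the first paragraph, $\ell\mid P(k)$ for $1\le k\le N-1$. This contradicts the identity $\sum_{k=0}^{N-1}(-1)^k\binom{N-1}kP(k)=0$. ∎

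## 6. Proof of the main theorems

**Lemma 6.1.** *Let $Z\subseteq\mathcal M_K$ be a closed irreducible subvariety of positive dimension in which the $S$-integral points are Zariski dense. After a finite extension of $K$, there are $\overline X$ and $D$ as in Section 2, and a proper generically finite surjection $X\to Z$, with the following properties.*

1. *The group $\Gamma$ is trivial modulo $3$.*
2. *Outside a proper closed subset of $Z$, each of the original integral points lifts to a point $x\in X(K)$.*
3. *These lifts satisfy $h_E(x)=m_S(x,E)+O(1)$ for every component $E$ of $D$.*

*We may also arrange that a given morphism from $Z$ to a projective variety extends to $\overline X$.*

*Proof.* Since its rational points are dense, $Z$ is geometrically irreducible. Resolve its singularities, take a geometric component of the level $3$ cover, and choose a suitable normal crossings compactification. This gives (1) and the last assertion. The Hermite–Minkowski theorem gives (2).

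The map $X\to\mathcal M_K$ is proper. So for each $v\notin S$ the function $\lambda_{E,v}$ is bounded on the lifts. By spreading out, it vanishes on them for all but finitely many $v$. This gives (3). ∎

*Proof of Theorem 1.1.* We may take the functions $\lambda_{B,v}$ to be nonnegative. By Noetherian induction it is enough to treat a subvariety $Z$ as in Lemma 6.1, and to prove the inequality outside a proper closed subset of $Z$.

Take $\overline X\to\overline M$ from that lemma, and an ample divisor $A$ on $\overline X$. The Kodaira–Spencer map is generically injective, because each polarized isomorphism class occurs only finitely often in $M$. By Proposition 4.4 and property (3), there is a $\delta>0$ such that, outside a proper closed subset,
$$\delta\,h_A(x)\le\sum_{E\text{ not removable}}m_S(x,E)+O(1).$$

By Proposition 4.3, each $E$ in this sum is small or maps into $B$. By Proposition 2.2, the small ones together contribute at most $\frac\delta2h_A(x)+O(1)$, outside a further proper closed subset. If $E$ maps into $B$, then $\lambda_{E,v}\le\lambda_{B,v}+O(1)$ by functoriality of Weil functions.

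Finally, $h$ is at most a constant multiple of $h_A$, plus $O(1)$. This proves the inequality. The finiteness statement follows from Northcott's theorem. ∎

*Proof of Theorem 1.2.* Enlarge $S$ so that $\mathcal O_{K,S}$ is a principal ideal domain in which $d$ is invertible. Every form with good reduction can then be scaled to have integral coefficients and unit discriminant. After adjoining the $(\deg\Delta)$-th roots of the $S$-units, it can be scaled to have $\Delta(f)=1$.

Let $\mathcal M$ be the affine scheme of forms with $\Delta(f)=1$. Over it consider the smooth family
$$F=f(x_1,\dots,x_N)+y_1^d+\dots+y_{d-N}^d=0$$
of hypersurfaces of degree $d$ in $\mathbb P^{d-1}$.

If the theorem fails, the closure of our integral points has a component $Z$ of positive dimension. Apply Lemma 6.1, arranging that $Z\to\Lambda$ extends to $\phi:\overline X\to\Lambda$. The map $\phi$ is generically finite onto its image, and by properness $D$ is the preimage of $\{\Delta=0\}$. So $D$ is big.

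Let $E$ be a component of $D$, with local equation $t$. Write $f=t^{-a}\tilde f$, where $\tilde f$ is regular and nonzero at the generic point of $E$. After extracting a $d$-th root of $t$ and rescaling the variables $x_i$, we obtain a model along $E$ with equation $\tilde f+\sum y_j^d=0$.

For $b\in E_1$, the form $\tilde f_b$ is singular and lies in $\Lambda$. The hypersurface $Y_b$ is therefore singular, and all its singular points have $y=0$. By the Thom–Sebastiani formula [Ko2, Proposition 8.21], its log canonical threshold at these points is at least
$$\min\Big(1,\ \frac Nd+\frac{d-N}d\Big)=1.$$
By Proposition 5.2, $E$ is small.

So $D$ is big and all of its components are small. Proposition 2.2 and property (3) now bound the height of the lifted points outside a proper closed subset. This contradicts their Zariski density. ∎

*Proof of Theorem 1.3.* We may assume $\zeta\in K$. The invariant divisors of degree $d$ form a finite union $\Lambda$ of linear subspaces, one for each character of $H_N$. If $\Lambda$ is nonempty, Lemma 5.3 shows that $d\ge N$ and that Theorem 1.2 applies. ∎

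**Remark 6.2.** The locus $B$ enters only through Lemma 4.2. Suppose one knew that, in every smoothing of a singular Calabi–Yau threefold with canonical singularities, the volume form has a period on some vanishing cycle that is not identically zero. The argument above would then prove that $\mathcal M(\mathcal O_{K,S})$ is finite whenever $\chi>-24$. We do not know whether this statement is true.

## References

[A1] *On Serre's uniformity question and the Bombieri–Lang conjecture*, arXiv:2612.13015.

[A2] *Entire curves on surfaces of general type*, arXiv:2612.24584.

[AM] N. Achenjang and J. Morrow, *Integral points on varieties with infinite étale fundamental group*, arXiv:2212.06210.

[An] Y. André, *On the Shafarevich and Tate conjectures for hyperkähler varieties*, Math. Ann. 305 (1996).

[BCHM] C. Birkar, P. Cascini, C. Hacon and J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

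[BCOV] M. Bershadsky, S. Cecotti, H. Ooguri and C. Vafa, *Kodaira–Spencer theory of gravity and exact results for quantum string amplitudes*, Comm. Math. Phys. 165 (1994).

[BG] E. Bombieri and W. Gubler, *Heights in Diophantine Geometry*, Cambridge, 2006.

[BH] W. Bruns and J. Herzog, *Cohen–Macaulay Rings*, Cambridge, 1998.

[CG] J. Carlson and P. Griffiths, *Infinitesimal variations of Hodge structure and the global Torelli problem*, Journées de Géométrie Algébrique d'Angers, 1980.

[CS] I. Cheltsov and C. Shramov, *Weakly-exceptional singularities in higher dimensions*, J. reine angew. Math. 689 (2014).

[CZ] P. Corvaja and U. Zannier, *On integral points on surfaces*, Ann. of Math. 160 (2004).

[De1] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[De2] P. Deligne, *Un théorème de finitude pour la monodromie*, in Discrete Groups in Geometry and Analysis, Birkhäuser, 1987.

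[ELV] J. Ellenberg, B. Lawrence and A. Venkatesh, *Sparsity of integral points on moduli spaces of varieties*, arXiv:2109.01043.

[Fa1] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).

[Fa2] G. Faltings, *A new application of Diophantine approximations*, in A Panorama of Number Theory, Cambridge, 2002.

[FL] H. Fang and Z. Lu, *Generalized Hodge metrics and BCOV torsion on Calabi–Yau moduli*, J. reine angew. Math. 588 (2005).

[Fu] O. Fujino, *Semi-stable minimal model program for varieties with trivial canonical divisor*, Proc. Japan Acad. Ser. A 87 (2011).

[GP] N. Garcia-Fritz and H. Pasten, *A criterion for non-density of integral points*, arXiv:2311.17701.

[Gr] G.-M. Greuel, *Der Gauß–Manin-Zusammenhang isolierter Singularitäten von vollständigen Durchschnitten*, Math. Ann. 214 (1975).

[JL] A. Javanpeykar and D. Loughran, *Complete intersections: moduli, Torelli, and good reduction*, Math. Ann. 368 (2017).

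[KK] J. Kollár and S. Kovács, *Log canonical singularities are Du Bois*, J. Amer. Math. Soc. 23 (2010).

[KLSV] J. Kollár, R. Laza, G. Saccà and C. Voisin, *Remarks on degenerations of hyper-Kähler manifolds*, Ann. Inst. Fourier 68 (2018).

[KM] T. Krämer and M. Maculan, *Arithmetic finiteness of very irregular varieties*, arXiv:2310.08485.

[Ko1] J. Kollár, *Subadditivity of the Kodaira dimension: fibers of general type*, Adv. Stud. Pure Math. 10 (1987).

[Ko2] J. Kollár, *Singularities of pairs*, Proc. Sympos. Pure Math. 62 (1997).

[Le] A. Levin, *Generalizations of Siegel's and Picard's theorems*, Ann. of Math. 170 (2009).

[Lo] E. Looijenga, *Isolated Singular Points on Complete Intersections*, Cambridge, 1984.

[LS] B. Lawrence and W. Sawin, *The Shafarevich conjecture for hypersurfaces in abelian varieties*, Ann. of Math. 202 (2025).

[LV] B. Lawrence and A. Venkatesh, *Diophantine problems and $p$-adic period mappings*, Invent. Math. 221 (2020).

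[Re] M. Reid, *Minimal models of canonical 3-folds*, Adv. Stud. Pure Math. 1 (1983).

[Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).

[SYZ] R. Sun, C. Yu and K. Zuo, *Rigidity criterion for certain Calabi–Yau families*, arXiv:2601.17894.
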